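# Irreducible representations of the double affine Hecke algebra of $GL_n$ at all roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cherednik and Ostrik classified the finite-dimensional irreducible representations of the double affine Hecke algebra of type $A_1$. We extend their classification at roots of unity to every rank in type $A$, with no restriction on the order of $q$ or on $t$. The irreducible representations are parametrised by a point of a character variety together with explicit partitions. We also determine how the Fourier transform and the modular group act on them.

## 1. Introduction

Let $q,v\in\mathbb C^\times$ and $t=v^2$. The double affine Hecke algebra $H=H_n$ of $GL_n$ is generated by $T_1,\dots,T_{n-1}$, commuting elements $X_1^{\pm1},\dots,X_n^{\pm1}$, and $\pi^{\pm1}$. Put $X_{i+n}=q^{-1}X_i$. The $T_i$ satisfy the braid relations, and

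$$(T_i-v)(T_i+v^{-1})=0,\quad T_iX_iT_i=X_{i+1},\quad T_iX_j=X_jT_i\ \ (j\not\equiv i,i+1 \bmod n),$$
$$\pi X_i=X_{i+1}\pi,\quad \pi T_i=T_{i+1}\pi\ \ (i\le n-2),\quad \pi^2T_{n-1}=T_1\pi^2 .$$

Set $Y_i=T_{i-1}^{-1}\cdots T_1^{-1}\pi T_{n-1}\cdots T_i$.

### Previous results

Cherednik and Ostrik [CO] classified the finite-dimensional irreducible modules in type $A_1$, and Cherednik [C2] determined the rigid ones. In higher rank, Vasserot [V] classified the simple modules of category $\mathcal O$ away from roots of unity. At roots of unity, the best higher-rank results I know are the following.

- Oblomkov [O] treats $q=1$ with $t$ not a root of unity. Then $H$ is an Azumaya algebra over a Calogero–Moser space.
- Varagnolo and Vasserot [VV] treat $q$ of sufficiently large order, with further restrictions on the parameters. They prove a derived equivalence with modules over an Azumaya algebra on a deformed Hilbert scheme. Their Theorem 4.2.7 gives applications to representations.
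- Ganev, Jordan and Safronov [GJS] prove the Azumaya property over the stable locus for the related quantum multiplicative quiver varieties, for $q$ of odd order.
- Bittmann, Chandler, Mellit and Novarini [BCMN] classify graded $X$-semisimple modules.

### Results

Throughout, $q$ has finite order $\ell\ge1$ and $t$ is arbitrary. Put $\zeta=t^\ell$, and let $m\le\infty$ be the order of $\zeta$. Let $e\le\infty$ be the least integer $\geq 2$ with $1+t+\dots+t^{e-1}=0$. Define the reduced affine variety

$$M_n=\{(A,B)\in GL_n^2:\ \operatorname{rk}(AB-\zeta BA)\le1\}/\!/GL_n .$$

Its points are isomorphism classes of semisimple pairs.

Let $M_r^s\subset M_r$ be the open set of irreducible pairs for which the rank is exactly one, and let $M^s_0$ be a point. Irreducible pairs with $AB=\zeta BA$ exist only if $m<\infty$. They have size $m$ and are classified by the scalars $p=(\alpha,\beta)=(A^m,B^m)\in\Sigma:=(\mathbb C^\times)^2$. We denote them by $V(p)$. Since rank is additive, every point of $M_n$ is uniquely of the form

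$$z=V_0\oplus V(p_1)^{\oplus w_1}\oplus\dots\oplus V(p_k)^{\oplus w_k},\qquad V_0\in M_r^s,\quad p_j\text{ distinct}. \tag{1}$$

**Theorem A.** The centre $Z$ of $H$ is isomorphic to $\mathcal O(M_n)$ and is a normal domain. The symmetric functions of the $X_i^\ell$ and of the $Y_i^\ell$ correspond to those of the eigenvalues of $A$ and of $B$.

Write $H_z=H/\mathfrak m_zH$. Call a nonempty partition *admissible* if it has empty $m$-core and is $e$-regular (no part occurs $e$ or more times). For $m=1$ the core condition is void, and for $m=\infty$ nothing is admissible.

In §7 we define explicit finite-dimensional graded algebras $\mathfrak B_w$. Their simple modules $L(\lambda)$ are lowest weight modules, indexed by the admissible partitions of $mw$.

**Theorem B (classification).** The simple $H$-modules are in bijection with the data

$$\big(V_0;\ \{(p_1,\lambda_1),\dots,(p_k,\lambda_k)\}\big),$$

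where $V_0\in M_r^s$, the $p_j\in\Sigma$ are distinct, the $\lambda_j$ are admissible, and $r+\sum|\lambda_j|=n$. The corresponding module has central character (1) with $w_j=|\lambda_j|/m$. Its dimension is

$$\ell^r\,n!\prod_j\frac{\dim L(\lambda_j)}{|\lambda_j|!}.$$

Moreover, $H_z$ is a matrix algebra over $\mathfrak B_{w_1}\otimes\dots\otimes\mathfrak B_{w_k}$.

Let $\tau_+$ be the automorphism that fixes $T_i,X_i$ and sends $\pi$ to $X_1\pi$. Let $\varphi$ be Cherednik's anti-involution $T_i\mapsto T_i$, $X_i\leftrightarrow Y_i^{-1}$, and put $\tau_-=\varphi\tau_+\varphi$. The $\tau_\pm$ generate the modular group action, and $\tau_+\tau_-^{-1}\tau_+$ is the Fourier automorphism. The *rescalings* are the automorphisms $X_i\mapsto sX_i$, $\pi\mapsto s'\pi$.

**Theorem C (Fourier transform).** Put $\epsilon=(-1)^{\ell-1}$. Twisting a simple module by $\tau_+$, by $\tau_-$ or by a rescaling changes $V_0$ and each $V(p_j)$ by

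$$(A,B)\mapsto(A,\epsilon BA),\qquad(\epsilon AB,B),\qquad(s^\ell A,s'^\ell B),$$

respectively. The partitions $\lambda_j$ do not change.

Hence a simple module is Fourier-invariant if and only if the Fourier automorphism fixes $V_0$ and permutes the labelled points $(p_j,\lambda_j)$. The modules with $r=0$ and $k=1$ are invariant, up to rescaling, under the whole modular group.

**Theorem D (dimensions).**

(a) Every simple module has dimension at most $n!\ell^n$. For $t\ne-1$, equality holds if and only if all $|\lambda_j|=1$.

(b) Let $2\le m<\infty$, and write $t^m=q^{-s}$ with $1\le s\le\ell$. The dimensions of the $L(\lambda)$ with $|\lambda|=m$ are

$$m\ell\sum_{i=0}^{j}(-1)^i\binom mi\big(s+(j-i)\ell\big)^{m-1},\qquad 0\le j\le m-1,$$

where $j=m-1$ is omitted if $s=\ell$.

In §10 we transfer the classification to type $A_{n-1}$, which for $n=2$ is the algebra of [CO].

**What is new.** To my knowledge, for $n\ge3$ this is the first classification of all simple modules that is valid at every root of unity $q$ and every $t$. The same applies to the description of the modular action on them. I claim no novelty for special cases covered by the works above. Two things are not done here. Other root systems are not treated, and for $|\lambda|>m$ we obtain $\dim L(\lambda)$ only as a sum of ranks of explicit matrices.

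**Sources of the methods.** Sections 3 and 4 adapt arguments of Wilson [W] and Oblomkov [O], and the generation of Coulomb branches by minuscule operators [BFN]. Section 5 uses the Poisson orders of Brown and Gordon [BG]. Section 6 is a version of Lusztig's reduction [L]. Section 7 applies the baby Verma method [G] to the algebra of $q$-Dunkl operators [BF, BEF]. The main new step is Proposition 9, which moves these lowest weight modules to the deepest stratum of $M_n$.

## 2. Preliminaries

Let $W=\mathbb Z^n\rtimes S_n$ be the group of bijections $g$ of $\mathbb Z$ with $g(i+n)=g(i)+n$. The translation $\Gamma_i$ adds $n$ to the integers congruent to $i$, and $\pi(i)=i+1$. Let $\mathcal K=\mathbb C(X)\rtimes W$ be the skew group ring, with $gX_i=X_{g(i)}g$. Let $H^f=\langle T_i\rangle$ and $\kappa(x,y)=(vx-v^{-1}y)/(x-y)$.

We use three standard facts [C1, M]. They hold with $q$ an indeterminate and under every specialisation.

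**(F1)** The formula $T_i=v+\kappa(X_i,X_{i+1})(s_i-1)$ embeds $H$ in $\mathcal K$. As a left $\mathbb C[X^{\pm1}]$-module, $H$ has a basis $T_g$, $g\in W$, with $T_g=\kappa_g\,g+(\text{shorter terms})$. Here $\kappa_g=\prod\kappa(X_i,X_j)$, over the pairs $i<j$ with $g^{-1}(i)>g^{-1}(j)$, taken modulo simultaneous shift by $n$.

**(F2)** The $Y_i$ commute, $Y_1\cdots Y_n=\pi^n$, and $Y^\mu=\kappa_{\Gamma^\mu}\Gamma^\mu+(\text{shorter terms})$. We have $H=\mathbb C[X^{\pm1}]\otimes H^f\otimes\mathbb C[Y^{\pm1}]$, and likewise in the opposite order. Symmetric functions of $X$ commute with the $T_i$. Symmetric functions of $Y$ commute with the $T_i$ and with $\pi$.

**(F3)** The anti-involution $\varphi$ exists.

Put $a_i=X_i^\ell$, $b_i=\Gamma_i^\ell$ and $\Lambda=\mathbb C[a^{\pm1}]^{S_n}$. The centre of $\mathcal K$ is $\mathbb C(a)[b^{\pm1}]^{S_n}$, and $Z$ is its intersection with $H$. So $\Lambda$ and $\varphi(\Lambda)$ are central.

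By (F2), $H$ is free of finite rank over $Z_0=\Lambda\otimes\varphi(\Lambda)$. Hence $Z$ is finite over $Z_0$, and all simple modules are finite-dimensional.

For $f\in\mathbb C(x)^\times$, let $\theta_f$ be the automorphism of $\mathcal K$ that fixes $\mathbb C(X)\rtimes S_n$ and sends $\Gamma_i$ to $f(X_i)\Gamma_i$. Then

$$\theta_f(\pi)=f(X_1)\pi,\qquad\theta_f(b_i)=F(a_i)b_i,\qquad\text{where } F(x^\ell)=\prod_{j=1}^{\ell} f(q^jx). \tag{2}$$

Every nonzero Laurent polynomial $F$ arises from a Laurent polynomial $f$. Note that $\tau_+=\theta_x$.

Put $\vartheta=\theta_{1/(1-x)}$, $\eta=\vartheta(\pi^{-1})=\pi^{-1}(1-X_1)$ and $D_i=\vartheta(Y_i^{-1})$. Define subalgebras of $H$, graded by the degree in $\pi$:

$$\mathcal H=\langle T_i,X_i^{\pm1}\rangle,\quad H^{\ge}=\langle\mathcal H,\pi\rangle,\quad H^{\le}=\langle\mathcal H,\eta\rangle,\quad H^+=\langle\mathcal H,\pi,\eta\rangle .$$

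The Bernstein relations give $H^\ge=\mathcal H\,\mathbb C[Y]=\mathbb C[Y]\,\mathcal H$ and $\langle\mathcal H,\pi^{-1}\rangle=\mathcal H\,\mathbb C[Y^{-1}]$. Applying $\vartheta$ gives $H^\le=\mathcal H\,\mathbb C[D_1,\dots,D_n]$.

Put $Z^+=Z\cap H^+$. Inverting the central element $\pi^{n\ell}$ turns $H^+$ into $H$ and $Z^+$ into $Z$.

## 3. The variety $M_n$

For a matrix $A$ with eigenvalues $a_i$, put $\delta(A)=\prod_{i\ne j}(a_i-a_j)(a_i-\zeta a_j)$. Let $M^A$ and $M^B$ be the open subsets $\delta(A)\ne0$ and $\delta(B)\ne0$ of $M=M_n$. For $\nu\in\mathbb Z^n$ put

$$K_{ij}=\frac{v^\ell a_i-v^{-\ell}a_j}{a_i-a_j},\qquad u_\nu=b^\nu\prod_{i\ne j}K_{ij}^{\max(0,\nu_j-\nu_i)} .$$

We identify subsets $I\subset\{1,\dots,n\}$ with their indicator vectors and put $c_j=u_{\{j\}}$. Consider the matrices

$$A=\operatorname{diag}(a_i),\qquad B_{jj}=c_j,\qquad B_{ij}=\frac{(1-\zeta)a_jc_j}{a_i-\zeta a_j}\quad(i\ne j). \tag{3}$$

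By Cauchy's determinant formula, the principal $I$-minor of $B$ is $u_I$. Hence that of $B^{-1}$ is $u_{-I}$.

**Lemma 1.**

(a) Formula (3) identifies $M^A$ with $\{(a,b)\in(\mathbb C^\times)^{2n}:\delta(A)\ne0\}/S_n$. Its coordinate ring is generated over $\Lambda[\delta(A)^{-1}]$ by the $\operatorname{tr}BA^i$ and $(\det B)^{-1}$.

(b) $M^A$ is dense in $M$. So $M$ is irreducible of dimension $2n$.

(c) $M_n^s$ is smooth. For $n\ge1$ it is empty if and only if $\zeta=1$.

*Proof.* Write $AB-\zeta BA=xy$, with $x$ a column and $y$ a row.

(a) Take $A$ diagonal, so that $(a_i-\zeta a_j)B_{ij}=x_iy_j$. If $\zeta\ne1$, then all $x_i\ne0$ because $B$ is invertible, and a diagonal conjugation gives (3). If $\zeta=1$, then $x_iy_i=0$. So $B$ is triangular after reordering, and the semisimplification is (3).

Thus the map to $M^A$ is onto. Since $\operatorname{tr}BA^i=\sum_j a_j^ic_j$, the Vandermonde determinant shows that the listed functions generate the coordinate ring of the source. So the map is also a closed embedding.

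(b) Let $R$ be the variety of solutions $(A,B,x,y)$. It is cut out by $n^2$ equations, so each component has dimension at least $n^2+2n$. It suffices to show that fixing the characteristic polynomial of $A$ leaves dimension at most $n^2+n$. Each component then dominates the space of characteristic polynomials.

With this polynomial fixed, the pairs $(A,x)$ form finitely many conjugacy classes. Indeed, multiplying each Jordan block by a unit of $\mathbb C[A]$ brings $x$ to one of finitely many forms.

Fix a class. Let $V$ and $V'$ be $\mathbb C^n$ with the operators $A$ and $\zeta A$, and put $Q=V/\mathbb C[A]x$. The class has dimension $n^2-\dim\operatorname{Hom}(Q,V)$. The cokernel of the linear map $(B,y)\mapsto AB-\zeta BA-xy$ is dual to

$$\{C:\ CA=\zeta AC,\ Cx=0\}=\operatorname{Hom}(Q,V').$$

So its kernel has dimension $n+\dim\operatorname{Hom}(Q,V')$. It remains to prove that $\dim\operatorname{Hom}(Q,V')\le\dim\operatorname{Hom}(Q,V)$.

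Let $f_i(s)$ and $g_i(s)$ count the Jordan blocks of size at least $i$ and eigenvalue $s$ in $V$ and in $Q$. The required inequality is

$$\sum_{i,s}g_i(s)f_i(s/\zeta)\le\sum_{i,s}g_i(s)f_i(s).$$

Since $\mathbb C[A]x$ is cyclic, $f_i-1\le g_i\le f_i$. So $f_i(s)>f_i(s')$ implies $g_i(s)\ge g_i(s')$, and the rearrangement inequality applies for each $i$.

(c) The cokernel of the differential of the equations of $R$ is dual to a space of matrices $C$ with $CA=\zeta AC$, $BC=\zeta CB$ and $Cx=0$. Over $M^s_n$, the invariant subspace $\ker C$ contains $x\ne0$, so $C=0$. Thus $R$ is smooth there. The group $GL_n\times\mathbb C^\times$, acting by conjugation and by rescaling $(x,y)$, acts there through a free action with closed orbits. By Luna's slice theorem $M_n^s$ is smooth.

For $\zeta\ne1$ the pairs (3) are irreducible. For $\zeta=1$ the open set $M_n^s$ misses the dense set $M^A$. ∎

## 4. The centre

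Regard (3) as matrices over $\mathbb C(a)[b^{\pm1}]$, and put $D=(1-A)B^{-1}$. For a Laurent polynomial $F$ and $1\le d\le n$, define

$$E_d(F)=\operatorname{tr}\wedge^d(BF(A)),\qquad E'_d(F)=\operatorname{tr}\wedge^d(F(A)D).$$

Counting inversions in (F1) gives $\kappa_{\Gamma^{\ell\nu}}\Gamma^{\ell\nu}=u_\nu$. The length of $\Gamma^{\ell\nu}$ is $\ell\|\nu\|$, where $\|\nu\|=\sum_{i<j}|\nu_i-\nu_j|$.

**Lemma 2.** The $d$-th elementary symmetric function of the $Y_i^{\pm\ell}$ is $\operatorname{tr}\wedge^dB^{\pm1}$. All $E_d(F)$ and $E'_d(F)$ lie in $Z^+$.

*Proof.* The $d$-th elementary symmetric function of the $Y_i^\ell$ is central, so it is a combination of the $b^\nu$. It is a polynomial of degree $d\ell$ in $Y$, so $\nu_i\ge0$ and $\sum\nu_i=d$. It is also $\pi^{n\ell}$ times a polynomial in $Y^{-1}$, so $\nu_i\le1$. By (F2) it therefore equals $\sum_{|I|=d}u_I=\operatorname{tr}\wedge^dB$. The case of $Y^{-\ell}$ follows.

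By (2), $E_d(F)=\theta_f(\operatorname{tr}\wedge^dB)$ and $E'_d(F)=\theta_{1/f}\vartheta(\operatorname{tr}\wedge^dB^{-1})$. Finally, $\theta_f(H^\ge)\subset H^\ge$ and $\theta_{1/f}(H^\le)\subset H^\le$. ∎

**Lemma 3.** $Z^+$ is generated by $\Lambda$ and the elements $E_d(F)$, $E'_d(F)$.

*Proof.* Put $\tilde u_\nu=u_\nu\prod_i(1-a_i)^{\max(0,-\nu_i)}$. Let $z=\sum z_\nu b^\nu\in Z^+$, and take $\nu$ in its support with $\|\nu\|$ maximal. We claim that

$$z_\nu b^\nu\in\mathbb C[a^{\pm1}]^{S_\nu}\,\tilde u_\nu, \tag{4}$$

where $S_\nu$ is the stabiliser of $\nu$. By (F1) and $S_n$-invariance, (4) holds with $u_\nu$ in place of $\tilde u_\nu$.

To obtain the extra factor, let $\mathcal O$ be $\mathbb C[X^{\pm1}]$ with all $a_i-a_j$ inverted. Consider

$$\bigoplus_{\mu\in\mathbb Z^n,\ g\in S_n}\mathcal O\cdot\prod_i\prod_{1\le j\le-\mu_i}(1-q^jX_i)\cdot\Gamma^\mu g .$$

This space contains $1$. It is stable under left multiplication by $\mathcal O$, $S_n$, $\Gamma_i$ and $\Gamma_i^{-1}(1-X_i)$, so it contains $H^+$. Hence $z_\nu$ is divisible in $\mathcal O$ by $\prod(1-a_i)^{\max(0,-\nu_i)}$. This product is coprime to the $K_{ij}$, which proves (4).

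For $j\ge1$ put $I_j=\{i:\nu_i\ge j\}$ and $J_j=\{i:\nu_i\le-j\}$. Then $\nu=\sum I_j-\sum J_j$ and $\tilde u_\nu=\prod\tilde u_{I_j}\prod\tilde u_{-J_j}$. Consider a product over the nonempty sets,

$$f_0\prod_jE_{|I_j|}(F_j)\prod_jE'_{|J_j|}(G_j),\qquad f_0\in\Lambda .$$

The triangle inequality for $\|\cdot\|$ is an equality exactly when all summands lie in one closed Weyl chamber. So the terms of maximal norm in this product form the sum over $S_n/S_\nu$ of the conjugates of

$$f_0\prod_j\prod_{i\in I_j}F_j(a_i)\prod_j\prod_{i\in J_j}G_j(a_i)\cdot\tilde u_\nu .$$

By polarisation, these coefficients span the algebra generated by $\Lambda$ and the symmetric Laurent polynomials in each of the sets of variables $I_j$, $J_j$. That algebra contains all power sums over each level set of $\nu$, so it is $\mathbb C[a^{\pm1}]^{S_\nu}$.

We can therefore cancel all terms of maximal norm in $z$. Induction on the norm finishes the proof. ∎

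**Proof of Theorem A.** By Lemma 1, $\mathcal O(M)$ embeds in the centre of $\mathcal K$. By Lemmas 2 and 3, $Z=Z^+[(\det B)^{-1}]\subset\mathcal O(M)$. By Lemma 1(a), $Z[\delta(A)^{-1}]=\mathcal O(M^A)$. This ring is regular and finite over $Z_0[\delta(A)^{-1}]$.

The involution $\iota(A,B)=((B^{-1})^{\mathsf T},(A^{-1})^{\mathsf T})$ of $M$ preserves $Z_0$ and exchanges $M^A$ with $M^B$. Applying $\iota$ and $\varphi$ respectively, we see that $\mathcal O(M^B)$ and $Z[\delta(B)^{-1}]$ are both normal and finite over $Z_0[\delta(B)^{-1}]$. They have the same fraction field, so they are equal.

Now $H$ is free over the factorial ring $Z_0$, in which $\delta(A)$ and $\delta(B)$ are coprime. Hence

$$\mathcal O(M)\subset Z[\delta(A)^{-1}]\cap Z[\delta(B)^{-1}]=Z .$$

This also exhibits $Z$ as an intersection of normal domains. ∎

Each $E'_d(F)\det B$ lies in the $\Lambda$-span of the $E_{n-d}(G)$, with $E_0=1$, by the polarisation argument above. So $Z$ is generated by $\Lambda$, the $E_d(F)$ and $(\det B)^{-1}$.

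## 5. The fibres are constant along strata

Deform $q$ to an indeterminate $\mathbf q$, keeping $v$ fixed. For $z\in Z$ with a lift $\tilde z$, the operator $[\tilde z,\cdot]/(\mathbf q-q)$ induces a derivation of $H$. This makes $H$ a Poisson $Z$-order [BG, §2.2]. We use the following result.

> **[BG, Theorem 4.2].** If two maximal ideals $\mathfrak m_z,\mathfrak m_{z'}$ of $Z$ contain the same Poisson ideals, then $H_z\cong H_{z'}$.

The bracket on $Z$ can be computed in $\mathcal K$. After normalisation it is

$$\{a_i,b_j\}=\delta_{ij}a_ib_j,\qquad\{a_i,a_j\}=\{b_i,b_j\}=0 .$$

By (3) and density, the Hamiltonian vector field of $\operatorname{tr}A^i$ is

$$(\dot A,\dot B)=(0,\ iBA^i). \tag{5}$$

**Lemma 4.** On $Z$ we have $\varphi=\iota^*$. In particular, $\iota$ reverses the bracket.

*Proof.* The two maps agree on $Z_0$, and $\varphi$ reverses the bracket. Apply $\varphi$ to the identity $\{\operatorname{tr}A^i,\operatorname{tr}B^j\}=ij\operatorname{tr}A^iB^j$. For $ij\ne0$ this gives

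$$\varphi(\operatorname{tr}A^iB^j)=\operatorname{tr}A^{-j}B^{-i}=\iota^*\operatorname{tr}A^iB^j .$$

Together with $\Lambda$, these functions generate the function field. ∎

By (2) and Lemma 4, $\tau_\pm$ and the rescalings act on $M$ by the formulas of Theorem C.

Fix $r,w_1,\dots,w_k$ as in (1). Let $P$ be the smooth connected variety of tuples $(V_0,p_1,\dots,p_k)$ with $V_0\in M_r^s$ and distinct $p_j$. Let $\psi:P\to M_n$ be the map (1).

**Proposition 5.** The algebras $H_{\psi(x)}$, $x\in P$, are all isomorphic. Their maximal ideals form a finite unramified covering $\tilde P\to P$.

*Proof.* *Step 1: $P$ is symplectic.* The bracket on $M_r$ is nondegenerate on $M^A$, hence on $M^B=\iota M^A$. The complement of their union has codimension at least two, because $Z$ is finite over $Z_0$. So the Pfaffian of the bracket has no zeros on the smooth variety $M_r^s$. Give the $j$-th copy of $\Sigma$ the bracket $\{\alpha,\beta\}=(m/w_j)\alpha\beta$.

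*Step 2: $\psi$ is Poisson.* Consider the $h\in Z$ for which the Hamiltonian fields of $\psi^*h$ and $h$ are $\psi$-related. They form a subalgebra.

On $V(\alpha,\beta)$, the function $\operatorname{tr}A^iB^j$ equals $m\alpha^{i/m}\beta^{j/m}$ if $m$ divides $i$ and $j$, and vanishes otherwise. It follows that the field of $\psi^*\operatorname{tr}A^i$ is given by (5) on every summand. So the subalgebra contains all $\operatorname{tr}A^i$.

The involution $\iota$ commutes with $\psi$ and reverses all the brackets. So the subalgebra contains all $\operatorname{tr}B^i$.

The birational maps $(A,B)\mapsto(A,BF(A))$ commute with $\psi$ on a dense open subset of $P$. They preserve the brackets, since they multiply $b_i$ by a function of $a_i$, and $\beta$ by a function of $\alpha$. So the subalgebra contains $\operatorname{tr}(BF(A))^i$ for $i>0$. By Newton's identities it is all of $Z$.

*Step 3: $\psi$ is an immersion.* Fix $x\in P$ and one of its summands. The summands are pairwise non-isomorphic simple modules over the group algebra of the free group on $A,B$. So some element $y$ of this algebra acts by $1$ on the chosen summand and by $0$ on the others. Then $y'=3y^2-2y^3$ has the same property to first order at $x$.

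For any word $u$, the function $\psi^*\operatorname{tr}(y'u)$ therefore agrees to first order with a positive multiple of the trace of $u$ on the chosen summand. Traces of words generate the coordinate rings [P], so $d\psi_x$ is injective.

*Step 4.* By Steps 1 and 3, the Hamiltonian fields of $\psi^*Z$ span every tangent space of $P$. By Step 2 they preserve the pullback of any Poisson ideal of $Z$. If this pullback vanishes at one point, it vanishes there to infinite order, and so it is zero. The theorem of Brown and Gordon now gives the first claim.

The coherent sheaf $\psi^*H$ has constant fibre dimension, so it is a vector bundle of algebras. The radicals of its fibres are the kernels of the trace form and have constant dimension, so they form a subbundle. The centre of the quotient is a bundle of commutative semisimple algebras. Its spectrum is $\tilde P$. ∎

The maps $\tau_+$, $\varphi$ and the rescalings act on $P$ summand by summand, and these actions lift to $\tilde P$.

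## 6. Separating the spectrum of $A$

Divide $\{1,\dots,n\}$ into consecutive blocks of sizes $n_0,\dots,n_k$. Let $\delta'=\prod(a_i-a_j)(a_i-\zeta a_j)$, over $i,j$ in different blocks. Put

$$\Lambda'=\mathbb C[a^{\pm1}]^{S_{n_0}\times\dots\times S_{n_k}}[\delta'^{-1}].$$

This ring is étale over $\Lambda$. A point of $\operatorname{Spec}(Z\otimes_\Lambda\Lambda')$ is a pair $(A,B)$ together with a splitting $A=\bigoplus A_j$ for which $\delta'\ne0$. Let $B_j$ be the corresponding diagonal blocks of $B$.

**Lemma 6.** There is an isomorphism

$$H\otimes_\Lambda\Lambda'\cong\operatorname{Mat}_{n!/\prod n_j!}\big((H_{n_0}\otimes\dots\otimes H_{n_k})[\delta'^{-1}]\big),$$

under which $\tau_+$ acts entrywise by $\tau_+\otimes\dots\otimes\tau_+$. On the spectra of the centres, it sends $(A,B)$ to the tuple of points

$$\big(A_j,\ B_jF_j(A_j)^{-1}\big)\in M_{n_j},\qquad F_j(x)=\prod_{i\notin\text{block }j}\frac{v^\ell a_i-v^{-\ell}x}{a_i-x}. \tag{6}$$

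*Proof.* The spectrum of $\mathbb C[X^{\pm1}]\otimes_\Lambda\Lambda'$ is a disjoint union of open subsets of the torus. They are indexed by the colourings $u$ of $\{1,\dots,n\}$ that have $n_j$ elements of colour $j$. Let $\varepsilon_u$ be the corresponding idempotents, and let $\varepsilon$ be the one for the colouring by blocks. We compute in $\mathcal K\otimes_\Lambda\Lambda'$, where $W$ permutes the $\varepsilon_u$.

Suppose $u(i)\ne u(i+1)$. Then $\kappa(X_i,X_{i+1})$ is a unit on the components $u$ and $s_iu$. So $H\otimes\Lambda'$ is generated by:

- the functions of $X$ on the components;
- the elements $\pi^{\pm1}\varepsilon_u$;
- the elements $T_i\varepsilon_u$ with $u(i)=u(i+1)$;
- the elements $s_i\varepsilon_u$ with $u(i)\ne u(i+1)$.

Let $g_u\in S_n$ carry the block colouring to $u$ and preserve the order within each colour. It is a product of transpositions of adjacent distinct colours. So the elements $g_u\varepsilon g_{u'}^{-1}$ lie in $H\otimes\Lambda'$, and they form a full system of matrix units.

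The corner algebra $\varepsilon(H\otimes\Lambda')\varepsilon$ is generated by the elements $\varepsilon g_{u'}^{-1}hg_u\varepsilon$, with $h$ in the list above. The four kinds of generator give, respectively, the functions of $X$, the elements $\pi^{\pm1}$ of the factors $H_{n_j}$, the generators $T$ of the factors, and $1$. All of these occur. This proves the isomorphism. The claim on $\tau_+=\theta_x$ holds because $\theta_x$ fixes the matrix units.

The isomorphism preserves the coordinates $a_i,b_i$. So (6) follows from (3) where $\delta(A)\ne0$. It holds everywhere by density. ∎

The algebra $H_1$ is a quantum torus, with fibres $\operatorname{Mat}_\ell(\mathbb C)$. Taking all $n_j=1$ therefore gives

$$H_z\cong\operatorname{Mat}_{n!\ell^n}(\mathbb C)\qquad\text{for } z\in M^A. \tag{7}$$

## 7. The deepest stratum

In this section $n=mw$, and $\Sigma$ is embedded in $M_n$ by $p\mapsto V(p)^{\oplus w}$. On $V(\alpha,\beta)$ we have $D^m=(1-\alpha)/\beta$.

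Restrict $Z^+$ to the curve $\{\alpha=1\}\subset\Sigma$. The elements of $\Lambda$ become constants. Each $E_d(F)$ becomes zero or a multiple of $\beta^{d/m}$, and $\operatorname{tr}B^m=n\beta$. The $E'_d(F)$ vanish, because $F(A)D$ is nilpotent. By Lemma 3, the image of $Z^+$ is $\mathbb C[\beta]$. Let $J$ be the kernel, and define

$$\mathfrak B=H^+/JH^+,\qquad\mathfrak B_w=\mathfrak B/\beta\mathfrak B .$$

Explicitly, $\mathfrak B_w$ is the quotient of $H^+$ by the relations

$$E_d(F)=E'_d(F)=0,\qquad\prod_i(x-X_i^\ell)=(x^m-1)^w .$$

The fibre of $\mathfrak B$ at $\beta\ne0$ is $H_z$ for $z=(1,\beta)\in\Sigma$, since $\pi^{n\ell}=\det B$ is invertible there.

**Lemma 7.** $H^+=H^\ge H^\le$. The grading of $\mathfrak B$ is bounded below, and $\mathfrak B_w$ is finite-dimensional.

*Proof.* For the first claim it suffices, by straightening words, to show that $\eta\mathcal H\pi\subset\mathcal H+\mathcal H\pi\mathcal H\eta\mathcal H$. We have $\eta\pi\in\mathcal H$, which settles $n=1$.

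For $n\ge2$, let $\mathcal H'=\langle X^{\pm1},T_2,\dots,T_{n-1}\rangle$. Then $\mathcal H=\mathcal H'+\mathcal H'T_1\mathcal H'$, $\eta\mathcal H'\subset\mathcal H\eta$ and $\mathcal H'\pi\subset\pi\mathcal H$. Finally, the relation $(1-X_1)T_1=T_1(1-X_2)+(v-v^{-1})X_2$ gives

$$\eta T_1\pi=\pi T_{n-1}\eta+(v-v^{-1})X_1 .$$

The elementary symmetric functions $E'_d(1)$ of the $D_i^\ell$ vanish in $\mathfrak B$. So the image of $\mathbb C[D_1,\dots,D_n]$ in $\mathfrak B$ is finite-dimensional. In $\mathfrak B_w$ the same holds for $\mathbb C[Y]$ and $\mathcal H$. ∎

We recall some facts on $H^f=\mathcal H/(X_1-1)$ [DJ, Ma]. Its simple modules $S(\lambda)$ are indexed by the $e$-regular partitions of $n$. The $X_i$ act as Jucys–Murphy elements. A symmetric function of them acts on $S(\lambda)$ by its value at the numbers $t^{c}$, where $c$ runs over the contents of the boxes of $\lambda$. Also, a partition has empty $m$-core if and only if its contents are equidistributed modulo $m$ [JK, §2.7].

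**Lemma 8.** The simple $\mathfrak B_w$-modules are graded modules $L(\lambda)$, one for each admissible partition $\lambda$ of $n$. The module $L(\lambda)$ is characterised by having lowest degree part $S(\lambda)$.

*Proof.* A simple module over a finite-dimensional $\mathbb Z$-graded algebra has a grading, unique up to shift. Its lowest part is killed by $\eta$, hence by $\pi\eta=1-X_1$. By Lemma 7, the degree zero part of $H^+$ acts on it through $\mathcal H$. So it is some $S(\lambda)$.

Conversely, let $S=S(\lambda)$ with $\lambda$ $e$-regular. In $H\otimes_{\mathcal H}S$ we have $\eta S=0$, so $H^+S=\mathbb C[Y]\otimes S$. By Lemma 7, this is the universal graded $H^+$-module generated by $S$ with $\eta S=0$. Its degree zero part is $S$. Hence it has a unique graded simple quotient $L(\lambda)$.

Central elements of nonzero degree kill $L(\lambda)$, and $\Lambda$ acts through the multiset $\{\zeta^c\}$. So $L(\lambda)$ is a $\mathfrak B_w$-module exactly when $\prod_c(x-\zeta^c)=(x^m-1)^w$. This says that $\lambda$ has empty $m$-core. ∎

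In particular, the dimension of the degree $j$ part of $L(\lambda)$ is the rank of the action map

$$\mathbb C[Y]_j\otimes S\to\operatorname{Hom}(\mathbb C[D_1,\dots,D_n]_j,\,S).$$

**Proposition 9.** $\mathfrak B\cong\mathfrak B_w\otimes\mathbb C[\beta]$ as $\mathbb C[\beta]$-algebras.

*Proof.* Put $N=\ell m$, and work first with the indeterminate $\mathbf q$. The relation $\pi X_i=X_{i+1}\pi$ gives

$$\Big[\sum X_i^N,\,Y_1\Big]=(1-\mathbf q^{-N})X_1^NY_1 .$$

Apply $\varphi$ and then $\vartheta$. For $h=\sum D_i^N$ we obtain

$$[h,X_1]=(1-\mathbf q^{-N})D_1^NX_1 .$$

By (F2), $h$ commutes with the $T_i$ and with $\eta$. At $\mathbf q=q$ it becomes the central element $\operatorname{tr}D^m$.

So $[h,\cdot]/(1-\mathbf q^{-N})$ specialises to a derivation $\partial$ of $H$, of degree $-N$, with

$$\partial T_i=\partial\eta=0,\qquad\partial X_1=D_1^NX_1 .$$

From $\pi\eta=1-X_1$ and $D_1=T_1^{-1}\cdots T_{n-1}^{-1}\eta$ we get

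$$\partial\pi=D_1^N\pi-D_1^{N-1}T_1^{-1}\cdots T_{n-1}^{-1}.$$

Hence $\partial$ preserves $H^+$.

On $Z$, the derivation $\partial$ is a nonzero multiple of $\{\operatorname{tr}D^m,\cdot\}$. On $\Sigma$ we have $\operatorname{tr}D^m=n(1-\alpha)/\beta$. By Step 2 of Proposition 5, $\partial$ is tangent to $\Sigma$, and there

$$\partial\alpha=c\,\alpha(\alpha-1)/\beta,\qquad\partial\beta=c\,\alpha$$

for a constant $c\ne0$. So $\partial$ is tangent to the curve $\alpha=1$ and preserves $J$.

Thus $\partial'=\partial/c$ is a derivation of $\mathfrak B$ with $\partial'\beta=1$. It has negative degree, so it is locally nilpotent by Lemma 7. Since $\beta$ is central, Taylor's formula gives $\mathfrak B=(\ker\partial')\otimes\mathbb C[\beta]$. Hence $\ker\partial'\cong\mathfrak B_w$. ∎

**Proposition 10.** For all $z\in\Sigma$ we have $H_z\cong\mathfrak B_w$. The covering $\tilde\Sigma\to\Sigma$ is trivial. Its sheets are labelled by the admissible partitions of $mw$, and $\tau_+$ preserves each sheet.

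*Proof.* The first claim follows from Propositions 5 and 9.

By Proposition 9 and Lemma 8, the covering is trivial over $\{\alpha=1\}$, with sheets labelled as stated. Applying $\varphi$, it is also trivial over $\{\beta=1\}$. Loops in these two curves generate $\pi_1(\Sigma,(1,1))$. So the covering is trivial, and we label its sheets using $\{\alpha=1\}$.

We have $\tau_+(\eta)=\eta X_1^{-1}$, so $\tau_+$ preserves $H^+$. It acts on $\Sigma$ by $(\alpha,\beta)\mapsto(\alpha,\pm\alpha\beta)$, so it acts on $\mathfrak B$ and on $\mathfrak B_w$. It preserves degrees and fixes $\mathcal H$ pointwise. So it fixes each $L(\lambda)$ up to isomorphism. By Proposition 9 it preserves each sheet. ∎

## 8. Proofs of Theorems B and C

Fix $P$ as in §5. Let $P^\circ\subset P$ be the dense Zariski open subset on which:

- $V_0\in M_r^A$;
- the $\alpha_j$ are distinct;
- no eigenvalue of $A$ on $V_0$ is an $m$-th root of any $\alpha_j$.

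Over $P^\circ$, Lemma 6 applies with $n_0=r$ and $n_j=mw_j$.

The substitution $B\mapsto BF(A)^{-1}$ turns $V(\alpha,\beta)^{\oplus w}$ into some $V(\alpha,\beta')^{\oplus w}$. So the points (6) lie in $M_r^A$ for $j=0$, and in $\Sigma\subset M_{n_j}$ for $j\ge1$. By (7) and Proposition 10,

$$H_{\psi(x)}\cong\operatorname{Mat}_{\ell^rn!/\prod(mw_j)!}\big(\mathfrak B_{w_1}\otimes\dots\otimes\mathfrak B_{w_k}\big)$$

for $x\in P^\circ$. By Proposition 5 this holds for all $x\in P$.

Lemma 6 is an isomorphism of families. So Proposition 10 shows that $\tilde P$ is trivial over $P^\circ$, with sheets labelled by the tuples $(\lambda_1,\dots,\lambda_k)$. Since $P$ is smooth and connected, $\pi_1(P^\circ)\to\pi_1(P)$ is onto. Hence $\tilde P$ is trivial, and the labelling extends uniquely. The dimension of the simple module is constant on each sheet.

Reordering the blocks in Lemma 6 only permutes the tensor factors. So $\lambda_j$ is attached to $p_j$ independently of the ordering. This proves Theorem B.

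By Lemma 6 and Proposition 10, $\tau_+$ preserves each sheet over $P^\circ$, hence over $P$. The involution $\varphi$ permutes the sheets, so $\tau_-=\varphi\tau_+\varphi$ also preserves each of them. The rescalings do too, because they form a connected group. Finally, the rescalings act transitively on $\Sigma$, which gives the statement for $r=0$, $k=1$. This proves Theorem C. ∎

## 9. Proof of Theorem D

We use a standard Cayley–Hamilton argument. Given $z\in M$, choose a formal arc through $z$ whose generic point lies in $M^A$. By (7), after a finite base change the generic fibre of $H$ is a matrix algebra. Choose a stable lattice in its simple module and reduce it at $z$. This gives an $H_z$-module $U$ of dimension $n!\ell^n$.

Suppose $y\in H$ kills $U$. The coefficients of its reduced characteristic polynomial lie in the normal ring $Z$, and the non-leading ones vanish at $z$. So $y$ is nilpotent in $H_z$. Thus the annihilator of $U$ in $H_z$ is a nil ideal, and *every simple $H_z$-module is a composition factor of $U$*.

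(a) The bound follows at once. If all $|\lambda_j|=1$, equality holds by Theorem B, since then each $\mathfrak B_{w_j}$ is $\operatorname{Mat}_\ell(\mathbb C)$.

If $t\ne-1$ and some $mw_j\ge2$, then $(mw_j)$ and $(mw_j-1,1)$ are both admissible. So $U$ has at least two composition factors, and the inequality is strict.

(b) Take $n=m$ and $z=V(1,1)$. The $X$-weights of a generic simple module form one orbit of $W/\ell\mathbb Z^n$, each occurring once. So the weights of $U$ are the elements of

$$\Omega=\{x\in(\mathbb C^\times)^m:\ x_1^\ell,\dots,x_m^\ell\text{ are the distinct $m$-th roots of }1\},$$

each occurring once. Hence the weight sets of the simple $H_z$-modules partition $\Omega$.

Each weight set is stable under $\pi$. It is also stable under $x\mapsto s_ix$ whenever $x_{i+1}/x_i\ne t^{\pm1}$, because the intertwiner $\kappa(X_i,X_{i+1})s_i$ is then invertible between the two weight spaces. We count the classes generated by these moves.

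For $y=(y_0,\dots,y_{m-1})\in(\mathbb R/\ell\mathbb Z)^m$, place the label $t^iq^{-c}$ at the point $y_i+c$, for each $c\in\mathbb Z/\ell$. If the $y_i$ are distinct and nonzero modulo $1$, the labels in the interval $(0,1)$, read from left to right, form an element of $\Omega$. This divides the torus into simplices of volume $1/m!$, in bijection with $\Omega$.

Crossing a wall applies $\pi^{\pm1}$ or some $s_i$. Put $y_m=y_0+s$. The move is forbidden exactly on the walls $y_i=y_{i-1}$, $1\le i\le m$. So the classes correspond to the connected components of the complement of these walls.

Let $g_i\in(0,\ell)$ represent $y_i-y_{i-1}$. The components are the sets $\sum g_i=s+j\ell$, where $0<s+j\ell<m\ell$. Each is the product of a circle and a convex slice of a cube. By inclusion–exclusion, its volume is

$$\frac{\ell}{(m-1)!}\sum_{i=0}^j(-1)^i\binom mi\big(s+(j-i)\ell\big)^{m-1}.$$

There are $m$ components if $s<\ell$, and $m-1$ if $s=\ell$. The admissible partitions of $m$ are the $m$ hooks, except that $(1^m)$ is excluded when $e=m$, that is, when $s=\ell$. By Theorem B there are thus exactly as many simple modules as classes. So each class is the weight set of one simple module. Multiplying the volumes by $m!$ gives the formula. ∎

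## 10. Type $A_{n-1}$

Choose any $\omega$ with $\omega^n=q$. Grade $H=\bigoplus H_{ij}$ by the degrees in $X$ and in $\pi$. Form the algebra $\bigoplus H_{ij}\otimes x^iy^j$, where $yx=\omega xy$. The elements $X_1\cdots X_n\otimes x^n$ and $\pi^n\otimes y^n$ are central in it. Setting both equal to $1$ gives the double affine Hecke algebra $H^{sl}$ of type $A_{n-1}$, with both lattices equal to the weight lattice. For $n=2$ and $\omega=q^{1/2}$ this is the algebra of [CO].

The group $\mu_n^2$ acts on $H^{sl}$ by rescalings. For $n=2$ it is generated by the automorphisms $\varsigma_x,\varsigma_y$ of [CO].

**Corollary E.** The simple $H^{sl}$-modules, up to $\mu_n^2$, are in bijection with the data of Theorem B, up to rescaling.

*Proof.* The simple $H$-modules up to rescaling are the simple modules of

$$\bar H=H/\big((X_1\cdots X_n)^\ell-1,\ \pi^{n\ell}-1\big)$$

up to $\mu_{n\ell}^2$. The algebras $H^{sl}$ and $\bar H$ are crossed products of the same ring $H_{00}$ with $(\mathbb Z/n)^2$ and $(\mathbb Z/n\ell)^2$. In both cases the group acts on $\operatorname{Irr}H_{00}$ through conjugation by $X_1$ and $\pi$.

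By Clifford theory, a simple module over either crossed product restricts to a semisimple $H_{00}$-module whose constituents form one orbit. Every orbit occurs. If $L$ and $L'$ give the same orbit, the abelian grading group has an eigenvector in $\operatorname{Hom}_{H_{00}}(L,L')\ne0$, so $L'$ is a character twist of $L$. Hence both sets are in bijection with the orbits on $\operatorname{Irr}H_{00}$. ∎

As a check, take $n=2$, $q^{1/2}$ of order $2N$, and $t=q^k$ with $2k\in\mathbb Z$ and $0<|k|<N/2$. Then $m=1$ for integral $k$, and $m=2$ for half-integral $k$. In both cases there are two classes with $r=0$ and a single point of $\Sigma$, labelled $(2)$ and $(1,1)$. This agrees with the exceptional Fourier-invariant modules of [CO]: $V_{2N\pm4|k|}$ in the first case, and $V^{\pm}_{2|k|}$ and $V_{2N-4|k|}$ in the second.
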